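\documentclass[10pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,mathrsfs,esint}
\usepackage[left=3.2cm,right=3.2cm,top=3.5cm,bottom=3.5cm]{geometry}
\usepackage[citecolor=blue,colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathbb{R}^{N\times n}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\Leb}{\mathscr{L}^{n}}
\newcommand{\HH}{\mathscr{H}}
\newcommand{\CC}{\operatorname{C}}
\newcommand{\LL}{\operatorname{L}}
\newcommand{\WW}{\operatorname{W}}
\newcommand{\BV}{\operatorname{BV}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\qc}{\mathrm{qc}}
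\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\ud}{\underline{\delta}}

\begin{document}
\title{On the singular set of BV minimizers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the singular set of a $\BV$ minimizer of a strongly quasiconvex integral of linear growth is negligible for the Hausdorff measure with gauge $r^{n}\log^{\gamma}(1/r)$, for every $\gamma<\frac14$. Previously it was only known to be Lebesgue negligible. The result is optimal up to the value of the exponent. We construct a smooth integrand and a minimizer whose singular set has positive measure for a gauge of the same form, and hence has full Hausdorff dimension.
\end{abstract}
\maketitle

\section{Introduction}
This paper concerns the size of the singular set in quasiconvex variational problems of linear growth. Let $\Omega\subset\R^{n}$ be open and bounded, $n\geq2$. For a continuous integrand $F\colon\M\to\R$ of linear growth and $v\in\BV(\Omega,\R^{N})$ one puts
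\[
\int_{\Omega}F(Dv)=\int_{\Omega}F(\nabla v)\dd x+\int_{\Omega}F^{\infty}\Bigl(\frac{\mathrm{d}D^{s}v}{\mathrm{d}|D^{s}v|}\Bigr)\dd|D^{s}v|,
\qquad F^{\infty}(z)=\limsup_{t\to\infty}\frac{F(tz)}{t}.
\]
We call $u\in\BV(\Omega,\R^{N})$ a \emph{minimizer} if $\int_{\Omega}F(Du)\leq\int_{\Omega}F(Dv)$ whenever $v\in\BV(\Omega,\R^{N})$ and $u-v$ has compact support in $\Omega$. Write $E(z)=\sqrt{1+|z|^{2}}-1$. \textsc{Gmeineder \& Kristensen} \cite{GK} studied minimizers under the following hypotheses, in which $\ell,L>0$:
\[
\begin{array}{ll}
(\mathrm{H}0)\qquad & F\text{ is }\CC^{2,1}_{\mathrm{loc}},\\[2pt]
(\mathrm{H}1) & |F(z)|\leq L(|z|+1)\text{ for all }z\in\M,\\[2pt]
(\mathrm{H}2) & F-\ell E\text{ is quasiconvex.}
\end{array}
\]
They proved \cite[Theorem 1.1]{GK} that for each $m>0$ there is $\varepsilon_{m}>0$ such that a minimizer $u$ is $\CC^{2,\alpha}$ on $B_{r/2}(x)$, for all $\alpha<1$, as soon as the ball $B=B_{r}(x)\subset\Omega$ satisfies
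\begin{equation}\label{sma}
|(Du)_{B}|<m\qquad\text{and}\qquad\fint_{B}E\bigl(Du-(Du)_{B}\bigr)<\varepsilon_{m}.
\end{equation}
Let $\Omega_{u}$ be the largest open set on which $u$ is $\CC^{2,\alpha}_{\mathrm{loc}}$ for all $\alpha<1$, and let $\Sigma_{u}=\Omega\setminus\Omega_{u}$ be the \emph{singular set}. Lebesgue's differentiation theorem then gives $\Leb(\Sigma_{u})=0$. To our knowledge no better estimate has been obtained under these hypotheses.

For $\gamma>0$ let $\HH^{n,\gamma}$ be the Hausdorff measure on $\R^{n}$ with gauge function $r^{n}\log^{\gamma}(1/r)$. An $\HH^{n,\gamma}$ null set is Lebesgue null, but not conversely. Our first result strengthens the conclusion of \cite{GK} with no additional assumption.

\begin{theorem}\label{thm:main}
Let $F$ be continuous and satisfy $\mathrm{(H1)}$ and $\mathrm{(H2)}$, let $u\in\BV(\Omega,\R^{N})$ be a minimizer, and let $0<\gamma<\frac14$. Then for $\HH^{n,\gamma}$ almost every $x\in\Omega$ there is a matrix $A_{x}$ such that
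\begin{equation}\label{lebpt}
\lim_{r\searrow0}\fint_{B_{r}(x)}|Du-A_{x}|=0 .
\end{equation}
If $F$ also satisfies $\mathrm{(H0)}$, then
\[
\HH^{n,\gamma}(\Sigma_{u})=0 .
\]
\end{theorem}

One would expect more, namely that $\Sigma_{u}$ has Hausdorff dimension strictly less than $n$. This is false. In fact Theorem \ref{thm:main} can at best be improved in the value of the exponent.

\begin{theorem}\label{thm:example}
There are absolute constants $N_{0}$ and $\gamma_{0}$ with the following property. For all $n\geq2$ and $N\geq N_{0}$ there exist an integrand $F\in\CC^{\infty}(\M)$ satisfying $\mathrm{(H1)}$ and $\mathrm{(H2)}$, a cube $\Omega\subset\R^{n}$, and a minimizer $u$, belonging to $\WW^{1,p}(\Omega,\R^{N})$ for every $p<\infty$, such that
\[
\HH^{n,\gamma_{0}}(\Sigma_{u})>0 .
\]
In particular $\Sigma_{u}$ has Hausdorff dimension $n$.
\end{theorem}

Partial regularity under quasiconvexity goes back to \textsc{Evans} \cite{Evans} and \textsc{Acerbi \& Fusco} \cite{AF87}. For convex integrals of linear growth it is due to \textsc{Anzellotti \& Giaquinta} \cite{AG}. The theorem of \cite{GK} has been extended to maps of bounded deformation \cite{Gm21}, to almost minimizers \cite{Li}, to $(p,q)$-growth \cite{GK24} and to constant rank constraints \cite{ILR}. In the linear growth setting, the dimension bounds that we know of require convexity, see for instance \cite{BGS,FPS}.

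For quasiconvex integrals the first dimension bound was that of \textsc{Kristensen \& Mingione} \cite{KM}, who showed that the singular set of a Lipschitz minimizer is uniformly porous. Very recently \textsc{De Filippis, Kristensen, Mingione \& Strong} \cite{DKMS} removed the Lipschitz assumption. They obtained $\dim\Sigma_{u}<n$ for integrands of $p$-growth, $p\geq2$, with $|F''(z)|\leq\Lambda(1+|z|^{2})^{(p-2)/2}$. Theorem \ref{thm:example} shows that their result has no counterpart under (H0)--(H2).

The known examples have much smaller singular sets. \textsc{Guerra \& Tione} \cite{GT} found a Lipschitz minimizer of a smooth strongly polyconvex integral with a singular set of codimension two. \textsc{Gmeineder} \cite{Gm26} found a $\BV$ minimizer that jumps across a line in the plane, for a convex integrand in ellipticity classes weaker than that of $E$.

\begin{remark}\label{rem:open}
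The supremum of the exponents $\gamma$ for which Theorem \ref{thm:main} holds in all dimensions lies in $[\frac14,\gamma_{0}]$. We have not determined it. The constants $\gamma_{0}$ and $N_{0}=4904$ in our proof have not been optimized, and the example says nothing about small $N$. Like \cite{GK}, we impose no bound on $F''$ at infinity.
\end{remark}

The proof of Theorem \ref{thm:main} combines a Caccioppoli inequality with orthogonality between scales. This is the strategy of \cite{KM,DKMS}, where the orthogonality comes from \textsc{Dorronsoro}'s theorem \cite{Dor}. In our setting the Caccioppoli inequality of \cite{GK} has a constant that depends in an uncontrolled way on the size of the gradient. We use instead an inequality with a uniform constant, at the price of a right-hand side that is linear rather than quadratic. This loss produces the logarithm.

For Theorem \ref{thm:example} we first construct $u$, and then an integrand $F\geq0$ that vanishes on the range of $\nabla u$, as is also done in \cite{GT}. The main task is to show that this range supports no oscillating gradients, with an estimate that is uniform at infinity. We do so by means of null Lagrangians, whose use in the construction of singular minimizers is due to \textsc{\v{S}ver\'ak \& Yan} \cite{SY}. Singular integrals and Lipschitz truncation enter as in the constructions of quasiconvex functions of linear growth by \textsc{M\"uller} \cite{Mu} and \textsc{Zhang} \cite{Zh}.

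\subsection{Organization of the paper}
Section \ref{sec:prelim} contains notation and auxiliary estimates. Theorem \ref{thm:main} is proved in Section \ref{sec:main} and Theorem \ref{thm:example} in Section \ref{sec:example}; these two sections are independent of each other. Section \ref{sec:ext} extends the first part of Theorem \ref{thm:main} to almost minimizers.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
We follow \cite{AFP} for measures and $\BV$ maps. For an $\M$-valued measure $\mu$ and a matrix $A$ we abbreviate $\mu-A\Leb$ to $\mu-A$. The measure $f(\mu)$ is defined by means of the recession function, as above. Further, $\fint_{B}=\Leb(B)^{-1}\int_{B}$ and $(\mu)_{B}=\mu(B)/\Leb(B)$. We put $\langle z\rangle=\sqrt{1+|z|^{2}}$. If $G$ is differentiable at $A$, the shifted integrand is
\[
G_{A}(z)=G(A+z)-G(A)-G'(A)[z].
\]

\subsection{Auxiliary estimates for the integrand $E$}
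The function $E(z)$ is comparable to $\min\{|z|,|z|^{2}\}$, and $\langle z\rangle^{-3}\Id\leq E''(z)\leq\Id$. By Taylor's formula for $|z|\leq1$ and convexity for $|z|>1$,
\begin{equation}\label{Elow}
E_{A}(z)\geq c(m)E(z)\qquad\text{if }|A|\leq m,
\end{equation}
with $c(m)>0$. Since $E_{A}\geq0$ and $E_{A}''\leq\Id$, we have $|E_{A}'|^{2}\leq2E_{A}$. Together with $|E_{A}'|\leq2$ this gives, for every $A$,
\begin{equation}\label{Eup}
E_{A}(z+z_{1}+z_{2})\leq2E_{A}(z)+2|z_{1}|+|z_{2}|^{2}.
\end{equation}

\begin{lemma}\label{lem:E}
Let $\mu$ be a bounded $\M$-valued measure on a ball $B$, let $A\in\M$ and let $0<\theta\leq1$. If $\fint_{B}E_{A}(\mu-A)\leq\theta^{2}/\langle A\rangle$, then $\fint_{B}|\mu-A|\leq3\theta\langle A\rangle$.
\end{lemma}

\begin{proof}
Write the $\R\times\M$-valued measure $(\Leb,\mu)$ in polar form as $(\zeta_{0},\zeta_{1})\nu$, where $\nu\geq0$ and $\zeta=(\zeta_{0},\zeta_{1})$ has unit length. Put $\omega=(\omega_{0},\omega_{1})=(1,A)/\langle A\rangle$. Since $E_{A}(z-A)=\langle z\rangle-\omega\cdot(1,z)$, we have $E_{A}(\mu-A)=\frac12|\zeta-\omega|^{2}\nu$.

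Let $e=\nu(B)/\Leb(B)$ and $X=\fint_{B}|\zeta-\omega|\dd\nu$. The Cauchy--Schwarz inequality gives $X^{2}\leq2\theta^{2}e/\langle A\rangle$. Integrating $\zeta_{0}-\omega_{0}$ gives $|1-e/\langle A\rangle|\leq X$. Hence $X^{2}\leq2\theta^{2}(1+X)$, and so $X\leq3\theta$. Finally, $\mu-A=\bigl((\zeta_{1}-\omega_{1})-(\zeta_{0}-\omega_{0})A\bigr)\nu$, whence $|\mu-A|\leq\langle A\rangle|\zeta-\omega|\nu$.
\end{proof}

\subsection{Quasiconvexity}
A continuous integrand $G$ is quasiconvex at $A$ if $G(A)\leq\int_{(0,1)^{n}}G(A+\nabla\varphi)\dd x$ for all compactly supported Lipschitz maps $\varphi\colon(0,1)^{n}\to\R^{N}$. It is quasiconvex if this holds at every $A$. We use two known facts.

First, let $G$ be quasiconvex with $|G(z)|\leq L(|z|+1)$, let $B$ be a ball, $u\in\BV(B,\R^{N})$, and let $a$ be affine. Then by \cite[Proposition 1]{KR},
\begin{equation}\label{qcBV}
\Leb(B)\,G(\nabla a)\leq\int_{B}G(Du)+L\int_{\partial B}|u-a|\dd\HH^{n-1}.
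\end{equation}

Second, let $G$ be Lipschitz and suppose that $G^{\qc}(A)=\inf_{\varphi}\int_{(0,1)^{n}}G(A+\nabla\varphi)\dd x$ is finite for all $A$, with $\varphi$ as above. Then $G^{\qc}$ is quasiconvex \cite[Appendix]{KP}, and it is clearly Lipschitz.

\subsection{Periodic gradient fields in the plane}
We regard $\T=\R^{2}/\mathbb{Z}^{2}$ as a probability space. We write $\PP$ for its measure, $\EE$ for the integral, and $\Var Z=\EE|Z-\EE Z|^{2}$. We identify $\R^{2}$ with $\mathbb{C}$, and a $2\times2$ matrix $z$ with its conformal and anticonformal parts $(z^{+},z^{-})\in\mathbb{C}^{2}$. Thus $(\nabla f)^{+}=\partial f$, $(\nabla f)^{-}=\bar\partial f$ and $\det z=|z^{+}|^{2}-|z^{-}|^{2}$.

In the next two lemmas $\varphi\colon\T\to\R^{N}$ is Lipschitz, $A\in\R^{N\times2}$, and
\[
A+\nabla\varphi=Z+R_{1}+R_{2}
\]
with bounded measurable fields $Z$, $R_{1}$, $R_{2}$.

\begin{lemma}\label{lem:minors}
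Suppose that $|Z|+|R_{2}|\leq b$, where $b\geq1$. Then every $2\times2$ minor $M$ satisfies
\[
|\EE M(Z)-M(\EE Z)|\leq c\Bigl(\EE|R_{1}|+\EE|R_{2}|^{2}+\bigl(\EE|R_{2}|^{2}\,\Var Z\bigr)^{1/2}\Bigr),\qquad c=c(b,N).
\]
\end{lemma}

\begin{proof}
We may assume that $\EE|R_{1}|\leq1$. Then $|A|\leq2b$, and $|\nabla\varphi|\leq2|R_{1}|$ wherever $|\nabla\varphi|>6b$. Lipschitz truncation (see \cite{AF84} and \cite[Section 6.6.3]{EG}; the proof is the same on $\T$) yields a map $\psi\colon\T\to\R^{N}$ with $|\nabla\psi|\leq c$ and
\[
\PP(\nabla\psi\neq\nabla\varphi)\leq c\,\EE\bigl[|\nabla\varphi|\one_{\{|\nabla\varphi|>6b\}}\bigr]\leq c\,\EE|R_{1}|.
\]
Hence $A+\nabla\psi=Z+R_{2}+\tilde R$ with $|\tilde R|\leq c$ and $\EE|\tilde R|\leq c\,\EE|R_{1}|$. The quadratic functional $Y\mapsto\EE M(Y)-M(\EE Y)=\EE M(Y-\EE Y)$ vanishes at $A+\nabla\psi$. Its value at $Z+R_{2}$ is therefore at most $c\,\EE|R_{1}|$ in modulus. Expanding it and using the Cauchy--Schwarz inequality gives the claim.
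\end{proof}

\begin{lemma}\label{lem:CZ}
Let $N=2$. Then $Z^{+}-\EE Z^{+}=\Gamma+\Theta$, where $\EE\Gamma=0$ and, with an absolute constant $c$,
\[
\EE|\Gamma|^{2}+\EE\min\{|\Theta|,1\}\leq c\bigl(\Var Z^{-}+\EE|R_{1}|+\EE|R_{2}|^{2}\bigr).
\]
\end{lemma}

\begin{proof}
If $\EE|R_{1}|>1$, take $\Gamma=0$. Otherwise let $\mathcal{S}$ be the periodic Beurling transform. It is a Calder\'on--Zygmund operator that annihilates constants, takes values of mean zero, and satisfies $\mathcal{S}\bar\partial\varphi=\partial\varphi$.

Let $R_{1}^{-}=f_{g}+f_{b}$ be the Calder\'on--Zygmund decomposition at height $1$. As in the proof of the weak type $(1,1)$ inequality \cite[Chapter II, \S2]{Stein}, we have $\EE|f_{g}|^{2}\leq c\,\EE|R_{1}|$. Moreover the integral of $|\mathcal{S}f_{b}|$ outside a set of measure at most $c\,\EE|R_{1}|$ is at most $c\,\EE|R_{1}|$. Now take
\[
\Gamma=\mathcal{S}(Z^{-}+R_{2}^{-}+f_{g})-(R_{2}^{+}-\EE R_{2}^{+}),\qquad\Theta=\mathcal{S}f_{b}-(R_{1}^{+}-\EE R_{1}^{+}).\qedhere
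\]
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}
The proof has three steps. Throughout, $F$ satisfies (H1) and (H2), and $u$ is a minimizer.

\subsection{A Caccioppoli inequality with uniform constant}

\begin{proposition}\label{prop:cacc}
Let $B_{r}=B_{r}(x_{0})\Subset\Omega$ and let $a$ be an affine map with gradient $A$. Then
\[
\int_{B_{r/2}}E_{A}(Du-A)\leq\frac{4(1+L/\ell)}{r}\int_{B_{r}}|u-a|\dd x .
\]
\end{proposition}

\begin{proof}
For almost every $s\in(\frac r2,r)$ we have $|Du|(\partial B_{s})=0$, and both traces of $u$ on $\partial B_{s}$ agree with its restriction. Put $I_{s}=\int_{\partial B_{s}}|u-a|\dd\HH^{n-1}$. Comparing $u$ with the map that equals $a$ in $B_{s}$ and $u$ outside gives
\[
\int_{B_{s}}F(Du)\leq\Leb(B_{s})F(A)+LI_{s}.
\]
By \eqref{qcBV} applied to $F-\ell E$,
\[
\Leb(B_{s})(F-\ell E)(A)\leq\int_{B_{s}}(F-\ell E)(Du)+(L+\ell)I_{s}.
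\]
Adding the two inequalities, we find $\int_{B_{s}}E(Du)-\Leb(B_{s})E(A)\leq(1+2L/\ell)I_{s}$. Since $|(Du-A)(B_{s})|\leq I_{s}$ and $|E'(A)|\leq1$, it follows that
\[
\int_{B_{s}}E_{A}(Du-A)\leq2(1+L/\ell)I_{s}.
\]
As $E_{A}\geq0$, integration over $s$ completes the proof.
\end{proof}

\subsection{Selection of a good scale}

\begin{proposition}\label{prop:scale}
Let $U\Subset\Omega$ be open. There is a constant $C$ with the following property. For every sufficiently large integer $K$ and every $m\geq1$ there are a radius $r\in[2^{-2K},2^{-K}]$ and a continuous field $A\colon\R^{n}\to\M$ with $\|A\|_{\LL^{1}}\leq C$ such that the function
\[
\mathscr{E}(y)=\langle A(y)\rangle\fint_{B_{r/2}(y)}E_{A(y)}\bigl(Du-A(y)\bigr)
\]
satisfies
\[
\int_{U_{m}}\mathscr{E}\dd y\leq Cm\Bigl(\frac{\log K}{K}\Bigr)^{1/2},\qquad\text{where }U_{m}=U\cap\{|A|\leq m\}.
\]
\end{proposition}

\begin{proof}
Let $\bar u\in\BV(\R^{n},\R^{N})$ have compact support and agree with $u$ near $\overline U$. Constants may depend on $\bar u$, $U$ and $L/\ell$, but not on $K$ or $m$. Put $J=\lfloor K/(2\log_{2}K)\rfloor$ and $r_{j}=2^{-K}K^{-2j}$ for $0\leq j\leq J$, so that $r_{j}\geq2^{-2K}$. Define $u_{J+1}=\bar u$ and, descending in $j$,
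\[
u_{j}(y)=\fint_{B_{r_{j}}(y)}u_{j+1}\dd x .
\]
For $j\leq J$ the gradient $f_{j}=\nabla u_{j}$ satisfies $\|f_{j}\|_{\LL^{1}}\leq C$, and $\|\bar u-u_{j}\|_{\LL^{1}}\leq Cr_{j}$. For $j<J$, $f_{j}(y)$ is the mean of $f_{j+1}$ over $B_{r_{j}}(y)$.

Let $\Phi(z)=m^{2}E(z/m)$, so that $0\leq\Phi(z)\leq m|z|$. By Fubini's theorem, for $j<J$,
\[
\int_{\R^{n}}\bigl(\Phi(f_{j+1})-\Phi(f_{j})\bigr)\dd y=\int_{\R^{n}}\fint_{B_{r_{j}}(y)}m^{2}E_{f_{j}(y)/m}\Bigl(\frac{f_{j+1}(x)-f_{j}(y)}{m}\Bigr)\dd x\dd y .
\]
The integrand on the right is nonnegative, and the left-hand sides add up to at most $Cm$. So one of them is at most $Cm/J$. For this $j$ put $r=r_{j}$, $A=f_{j}$ and
\[
\beta(y)=\fint_{B_{r}(y)}|f_{j+1}-A(y)|\dd x .
\]
By \eqref{Elow} and Jensen's inequality, $\int_{U_{m}}\min\{\beta^{2},m\beta\}\dd y\leq Cm/J$. On $U_{m}$ we have $\langle A\rangle\leq2m$, and therefore $\int_{U_{m}}\langle A\rangle^{2}\dd y\leq Cm$. Treating the sets $\{\beta\leq m\}$ and $\{\beta>m\}$ separately, we get
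\begin{equation}\label{beta}
\int_{U_{m}}\langle A\rangle\beta\dd y\leq(Cm)^{1/2}(Cm/J)^{1/2}+Cm/J\leq CmJ^{-1/2}.
\end{equation}

For $y\in U$ let $a$ be the affine map with gradient $A(y)$ that has the same mean as $u_{j+1}$ on $B_{r}(y)$. Proposition \ref{prop:cacc} and Poincar\'e's inequality give
\[
\mathscr{E}(y)\leq C\langle A(y)\rangle\Bigl(\beta(y)+\frac1r\fint_{B_{r}(y)}|\bar u-u_{j+1}|\dd x\Bigr).
\]
The second term contributes at most $Cmr_{j+1}/r_{j}=CmK^{-2}$ to the integral over $U_{m}$. The first is controlled by \eqref{beta}.
\end{proof}

\subsection{Covering and conclusion}
Fix open sets $U'\Subset U\Subset\Omega$. Choose $\gamma'\in(\gamma,\frac14)$ and $\epsilon>0$ with $2\gamma'+2\epsilon<\frac12$. For a large integer $K$ put $m=K^{\gamma'}$ and $\theta=K^{-\epsilon}$. Call $x\in U'$ \emph{$K$-good} if there is a matrix $A_{K}$ such that
\begin{equation}\label{good}
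\fint_{B_{\rho}(x)}|Du-A_{K}|\leq3\theta\langle A_{K}\rangle\qquad\text{for all }\rho\in[2^{-8K},2^{-3K}].
\end{equation}

We first cover the points that are not $K$-good. Take $r$ and $A$ from Proposition \ref{prop:scale} and tile $\R^{n}$ by cubes $Q$ of diameter $r/4$. For large $K$, the cubes that meet $U'$ lie in $U$. Among these, the cubes with $\Leb(Q\cap U_{m})<\frac12\Leb(Q)$ have total measure at most $2\Leb(\{|A|>m\})\leq C/m$. We put them in the cover.

In each remaining cube choose $y\in Q\cap U_{m}$ with $\mathscr{E}(y)\Leb(Q)\leq2\int_{Q\cap U_{m}}\mathscr{E}$. If $x\in Q\cap U'$ is not $K$-good, then by Lemma \ref{lem:E} there is $\rho\in[2^{-8K},2^{-3K}]$ with
\[
\Leb(B_{\rho}(x))<\theta^{-2}\langle A(y)\rangle\int_{B_{\rho}(x)}E_{A(y)}\bigl(Du-A(y)\bigr).
\]
These balls lie in $B_{r/2}(y)$. By Vitali's covering lemma, the fivefold enlargements of a disjoint subfamily cover all such points $x$. Their total measure is at most $C\theta^{-2}\mathscr{E}(y)\Leb(Q)$.

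Altogether, the points of $U'$ that are not $K$-good are covered by sets $X_{i}$ with diameters in $[2^{-8K},2^{-K}]$ and
\[
\sum_{i}(\operatorname{diam}X_{i})^{n}\leq C\Bigl(K^{-\gamma'}+K^{\gamma'+2\epsilon}\Bigl(\frac{\log K}{K}\Bigr)^{1/2}\Bigr)\leq CK^{-\gamma'}.
\]
Hence $\sum_{i}(\operatorname{diam}X_{i})^{n}\log^{\gamma}(1/\operatorname{diam}X_{i})\leq CK^{\gamma-\gamma'}$. This is summable when $K$ runs through the powers of $2$. Consequently $\HH^{n,\gamma}$ almost every $x\in U'$ is $K$-good for all large powers of $2$.

Fix such a point. The radius $2^{-8K}$ is admissible in \eqref{good} for both $K$ and $2K$, so
\[
|A_{2K}-A_{K}|\leq3K^{-\epsilon}\bigl(\langle A_{K}\rangle+\langle A_{2K}\rangle\bigr).
\]
Since $K^{-\epsilon}$ is summable over the powers of $2$, the sequence $(A_{K})$ is bounded, and then it converges to some $A_{x}$. The intervals in \eqref{good} cover all small radii, so \eqref{lebpt} follows. Exhausting $\Omega$ by such sets $U'$ proves the first assertion.

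At a point where \eqref{lebpt} holds, all small balls centred there satisfy \eqref{sma} with $m=|A_{x}|+1$. Under (H0) the point therefore belongs to $\Omega_{u}$ by \cite[Theorem 1.1]{GK}. This proves Theorem \ref{thm:main}. \qed

\section{Proof of Theorem \ref{thm:example}}\label{sec:example}
The proof has five steps. Until the last one we take $n=2$ and identify $\R^{2}$ with $\mathbb{C}$. The construction depends on a large integer $q\geq10$, which is fixed in Subsection \ref{sec:rigid}. The symbol $\lesssim$ denotes an inequality up to an absolute constant. Until $q$ has been fixed, these constants are independent of $q$.

The components of $u$ have the following roles. One of them, $v$, sends $\nabla u$ to infinity on a Cantor set $S$, and its gradient roughly records the generation. The complement of $S$ is covered by discs of finitely many colours. The components $Y^{j}$ and $V^{j}$ force a gradient field with values near the range of $\nabla u$ to take almost all of these values from discs of a single colour $j$. On those discs a further component $H^{j}$ is holomorphic, so that its gradient cannot oscillate, and this gradient controls all the others.

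\subsection{The Cantor set}
Put $M_{i}=2^{2^{i}}$ and $m_{i}=9q2^{i}$, and choose $i_{0}\geq1$ such that $m_{i}\leq M_{i}$ for $i\geq i_{0}$. We call the integers $k\geq0$ \emph{levels} and divide them into consecutive \emph{blocks}, numbered $i=i_{0},i_{0}+1,\dots$. Block $i$ consists of $m_{i}$ \emph{fast} levels, then $M_{i}$ \emph{slow} levels, and then $m_{i}$ further fast levels. Put $\delta_{k}=\frac12$ if $k$ is fast, and $\delta_{k}=1/M_{i}$ if $k$ is a slow level of block $i$.

Define amplitudes $a_{k}$ by $a_{0}=1/q$ and
\[
a_{k+1}/a_{k}=2^{-1/q},\quad1,\quad2^{1/q}
\]
according as $k$ lies in the first, second or third part of its block. Thus every block starts with amplitude $1/q$. On block $i$ we have
\[
t_{i}:=q^{-1}M_{i}^{-9}\leq a_{k}\leq q^{-1},
\]
with $a_{k}=t_{i}$ at the slow levels. Put $d_{k}=a_{k}$ for fast $k$, $d_{k}=0$ for slow $k$, and $T_{k}=\sum_{l<k}d_{l}$. Then $T_{k}\to\infty$. Since $|a_{k+1}-a_{k}|\leq d_{k}/q$, we have
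\begin{equation}\label{cone}
|a_{k}-a_{l}|\leq|T_{k}-T_{l}|/q\qquad\text{for all }k,l .
\end{equation}

The only square of level $0$ is a closed unit square $Q_{0}$. A square $Q$ of level $k$, with side $s_{k}$ and centre $x_{Q}$, is divided into four quadrants. Its \emph{children}, which have level $k+1$, are the closed squares concentric with these quadrants and of side $s_{k+1}=\frac12(1-\delta_{k})s_{k}$. The \emph{frame} of $Q$ is $Q$ minus its children. Let $S$ be the set of points that lie in a square of every level. Each $x\in Q_{0}\setminus S$ lies in exactly one frame, whose level we denote by $k(x)$.

We also attach a \emph{label} $\lambda_{Q}\in[0,1)$ to each square. Put $\lambda_{Q_{0}}=0$. Number the children of $Q$ by $\iota=0,1,2,3$ according to their position, and give child $\iota$ the label $(2\iota+\lambda_{Q})/8$. If the labels of two squares of the same level differ by less than $\frac18$, then the two squares have the same position within their parents, and the labels of the parents differ by $8$ times as much.

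\begin{lemma}\label{lem:cantor}
The set $S$ is Lebesgue null. The probability measure $\varpi$ on $S$ that gives mass $4^{-k}$ to each square of level $k$ satisfies $\varpi(B_{r}(x))\lesssim r^{2}\log^{148q}(1/r)$ for all $x$ and all small $r$.
\end{lemma}

\begin{proof}
The squares of level $k$ have total area $\mu_{k}=4^{k}s_{k}^{2}=\prod_{l<k}(1-\delta_{l})^{2}$, which tends to $0$. Block $i$ contributes the factor
\[
4^{-2m_{i}}(1-1/M_{i})^{2M_{i}}\geq M_{i}^{-37q},
\]
and $\prod_{l\leq i}M_{l}\leq M_{i}^{2}$. If $k$ lies in block $i>i_{0}$, then $k\geq M_{i-1}=M_{i}^{1/2}$, so $\mu_{k}\geq M_{i}^{-74q}\geq k^{-148q}$.

Given a small $r$, choose $k$ with $s_{k+1}\leq r<s_{k}$. A disc of radius $r$ meets a bounded number of squares of level $k$, so its mass is $\lesssim s_{k}^{2}/\mu_{k}\lesssim r^{2}k^{148q}$. Finally, $r<s_{k}\leq2^{-k}$.
\end{proof}

\subsection{The map}
\subsubsection*{Cells}
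For $k\geq1$ put
\[
\rho_{k}=\tfrac1{200}s_{k}\min\{\delta_{k-1},\delta_{k},\delta_{k+1}\},\qquad\ud_{k}=\min\{\delta_{l}:|l-k|\leq3\}.
\]
For a square $Q$ of level $k$, let $N(Q)$ be the open $4\rho_{k}$-neighbourhood of its frame. The square $Q$ has distance $\delta_{k-1}s_{k-1}/4$ from the boundary of the quadrant that contains it. Hence $N(Q)$ lies in that quadrant, at distance at least $\delta_{k-1}s_{k-1}/8$ from its boundary. Also, $N(Q)$ penetrates the children of $Q$ to a depth less than $\delta_{k+1}s_{k+1}/8$. This implies:
\begin{itemize}
\item[(G)] $N(Q)$ is covered by the frames of $Q$, its parent and its children. If $N(Q)$ meets $N(Q')$ and $Q\neq Q'$, then one of the two squares is the parent of the other.
\end{itemize}

The \emph{cells} of $Q$ are the points $c\in x_{Q}+\rho_{k}\mathbb{Z}^{2}$ at distance at most $\rho_{k}$ from the frame of $Q$. A cell is always understood together with its square and its level. Let $B_{c,r}$ be the open disc with centre $c$ and radius $r\rho_{k}$. The discs $B_{c,3/4}$ cover the frame of $Q$, and $B_{c,3}\subset N(Q)$.

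The \emph{colour} of $c$ is the pair $(k\bmod2,\ (c-x_{Q})/\rho_{k}\bmod7)$, so there are $98$ colours. By (G), distinct cells of the same colour have disjoint discs $B_{c,3}$.

Fix a smooth, radial, radially nonincreasing function $\eta\colon\R^{2}\to[0,1]$ that equals $1$ on $B_{3/4}(0)$ and has compact support in $B_{1}(0)$. Put $\eta_{c,r}(x)=\eta((x-c)/(r\rho_{k}))$. The functions $\theta_{c}=\eta_{c,1}/\sum_{c'}\eta_{c',1}$ form a partition of unity on the union of the frames of level at least $1$.

\subsubsection*{The component $v$}
Fix a smooth function $\chi$ that equals $1$ on $[-0.4,0.4]^{2}$ and has compact support in $(-0.45,0.45)^{2}$. Define
\[
y_{k}(x)=\sum_{Q\text{ of level }k}\chi\Bigl(\frac{x-x_{Q}}{s_{k}}\Bigr)(x-x_{Q})\quad\text{for fast }k,\qquad v=\sum_{k\text{ fast}}d_{k}y_{k}.
\]
The children of a fast square lie in the concentric square of $\frac34$ times its side, and $4\rho_{k}\leq s_{k}/100\leq s_{k+1}/25$. Hence, if $Q$ has level $k$, then on $N(Q)$ we have $\nabla y_{l}=\Id$ for fast $l<k$ and $y_{l}=0$ for fast $l>k$. With $\Xi(\xi)=\nabla(\chi(\xi)\xi)$ it follows that
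\begin{equation}\label{clock}
\nabla v(x)=T_{k}\Id+d_{k}\,\Xi\Bigl(\frac{x-x_{Q}}{s_{k}}\Bigr)\qquad\text{for }x\in N(Q).
\end{equation}

\subsubsection*{A field with constant divergence}
Let $Q$ have level $k$. For each child $Q'$ choose a smooth function $\chi_{Q'}$ that equals $1$ near $Q'$, has compact support in the open quadrant containing $Q'$, and satisfies $|\nabla^{p}\chi_{Q'}|\lesssim(\delta_{k}s_{k})^{-p}$ for $p\leq3$. Up to translation we take the same function for all squares of a given level. Let $l_{Q'}$ be the affine function with $l_{Q'}(x_{Q'})=0$ and $\nabla^{\perp}l_{Q'}=x_{Q'}-x_{Q}$. On the frame of $Q$ put
\[
V(x)=x-x_{Q}-\sum_{Q'}\nabla^{\perp}(\chi_{Q'}l_{Q'})(x).
\]
Then $V=x-x_{Q}$ near $\partial Q$ and $V=x-x_{Q'}$ near $\partial Q'$. So $V$ is smooth on $Q_{0}\setminus S$, and
\begin{equation}\label{flux}
\operatorname{div}V=2,\qquad|\nabla^{p}V|\lesssim s_{k}^{1-p}\delta_{k}^{-1-p}\quad\text{on frames of level }k,\quad p=0,1,2 .
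\end{equation}

\subsubsection*{Phases}
A \emph{phase} is a set $I=\{k_{1},\dots,k_{2}\}$ of consecutive levels of one of the following two kinds.
\begin{itemize}
\item Every block is a phase, of \emph{class} $0$.
\item Let $\nu$ be an integer such that all integers within distance $2q+3$ of $q\nu$ are fast levels. Then $\{q\nu-2q,\dots,q\nu+2q-1\}$ is a phase, called \emph{short}. Its class is the number in $\{1,2,3,4\}$ congruent to $\nu$ modulo $4$.
\end{itemize}
Distinct phases of the same class are disjoint, and the levels $k_{1}$, $k_{2}$ are always fast. Put
\[
t_{I}=\min_{k\in I}a_{k},\qquad\delta_{I}=\min_{k\in I}\delta_{k},\qquad\Lambda_{I}=\#I+1/\delta_{I}.
\]
Note that $\ud_{k}\geq\delta_{I}$ for $k\in I$. For block $i$ we have $t_{I}=t_{i}$, $\delta_{I}=1/M_{i}$ and $\Lambda_{I}\leq4M_{i}$. For a short phase we have $\delta_{I}=\frac12$, $\Lambda_{I}=4q+2$, and $a_{k}\leq16t_{I}$ on $I$.

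The \emph{cells of $I$} are the cells with levels $k_{1}+2,\dots,k_{2}-2$. For such a cell $c$, belonging to a square $Q$ of level $k$, define its \emph{code}
\[
\kappa_{c}(x)=\Bigl(\frac{x-x_{Q}}{s_{k}},\ \lambda_{Q},\ \frac{k-k_{1}}{\#I}\Bigr)\in\mathbb{C}^{3}.
\]
Let $h_{c}$ be the holomorphic primitive of $\kappa_{c}$ that vanishes at $c$. For each colour $j$ put
\[
Y^{j}=y_{k_{1}}-y_{k_{2}}-\sum_{c}\eta_{c,2}(x)\,(x-c),\qquad V^{j}=\delta_{I}^{2}\sum_{c}\theta_{c}V,\qquad H^{j}=\sum_{c}\eta_{c,3}\,h_{c},
\]
where the sums run over the cells of $I$ of colour $j$. Let $W_{I}=(Y^{j},V^{j},H^{j})_{j}\colon Q_{0}\to\R^{980}$. Finally, define
\[
w_{r}=\sum_{I\text{ of class }r}t_{I}W_{I},\qquad w=(w_{0},\dots,w_{4}),\qquad u(x)=\bigl(\tfrac12x^{2},\,v(x),\,w(x)\bigr)\in\R^{N_{0}},
\]
where $x^{2}$ is the complex square and $N_{0}=4904$. We abbreviate $g=(\bar\partial v,\nabla w)$.

\begin{lemma}\label{lem:map}
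The map $u$ is smooth on $Q_{0}\setminus S$ and belongs to $\WW^{1,p}$ for all $p<\infty$. Moreover:
\begin{itemize}
\item[(a)] For each phase $I$ we have $|\nabla W_{I}|\lesssim1$, and $\nabla W_{I}=0$ on frames whose level is not in $I$. For $x\in Q_{0}\setminus S$,
\[
|\partial v(x)-T_{k(x)}|+|g(x)|\lesssim a_{k(x)}.
\]
\item[(b)] If $c,c'$ are cells of a phase $I$, and $x\in B_{c,2}$, $x'\in B_{c',2}$, then
\begin{align*}
|\nabla W_{I}(x)-\nabla W_{I}(x')|&\lesssim\Lambda_{I}|\kappa_{c}(x)-\kappa_{c'}(x')|,\\
|g(x)-g(x')|&\lesssim(a_{k(x)}+a_{k(x')})\Lambda_{I}|\kappa_{c}(x)-\kappa_{c'}(x')|.
\end{align*}
\end{itemize}
\end{lemma}

\begin{proof}
Let $c$ be a cell of $I$ of level $l$, and put $\delta=\min_{|l'-l|\leq2}\delta_{l'}\geq\delta_{I}$. By (G), the discs that meet $B_{c,3}$ have radius $\gtrsim\delta s_{l}$, and they have bounded overlap. Hence $|\nabla^{p}\theta_{c}|\lesssim(\delta s_{l})^{-p}$ for $p\leq2$. By \eqref{flux},
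\[
|\nabla(\theta_{c}V)|\lesssim\delta^{-2},\qquad|\nabla^{2}(\theta_{c}V)|\lesssim\delta^{-3}s_{l}^{-1}.
\]
The terms $\eta_{c,2}(x)(x-c)$ and $\eta_{c,3}h_{c}$ have first derivatives $\lesssim1$ and second derivatives $\lesssim1/\rho_{l}$. It follows that
\begin{equation}\label{Wbounds}
|W_{I}|+|\nabla W_{I}|\lesssim1,\qquad|\nabla^{2}W_{I}|\lesssim\frac{1}{\ud_{k}s_{k}}\quad\text{on }N(Q),\ Q\text{ of level }k .
\end{equation}
The map $W_{I}$ is smooth and vanishes outside the squares of level $k_{1}$. On squares of level $k_{2}+1$ we have $\nabla y_{k_{1}}=\nabla y_{k_{2}}=\Id$, and no disc of a cell of $I$ enters these squares. Together with \eqref{clock} this gives (a).

The series defining $u$ are locally finite off $S$. They converge in $\WW^{1,p}$ because $\sum_{k\text{ fast}}\mu_{k}^{1/p}<\infty$ and each level is the first level of at most two phases.

We turn to (b). If $c$ and $c'$ have different levels, their codes differ by at least $1/\#I$, and (b) follows from (a). So let them belong to squares $Q$, $Q'$ of the same level $k$. Put $\xi=(x-x_{Q})/s_{k}$, $\xi'=(x'-x_{Q'})/s_{k}$ and $\Delta=|\xi-\xi'|+|\lambda_{Q}-\lambda_{Q'}|$. We claim that for \emph{every} phase $J$,
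\begin{equation}\label{determ}
|\nabla W_{J}(x)-\nabla W_{J}(x')|\lesssim\Delta/\ud_{k}.
\end{equation}

By (a) we may assume that $\Delta<\ud_{k}/200$. Then the labels of $Q$ and $Q'$ differ by less than $\frac18$, so the translation by $x_{Q'}-x_{Q}$ carries the parent of $Q$ onto the parent of $Q'$. By (G), the restriction of $\nabla W_{J}$ to $N(Q)$ is built from $V$, the $\nabla y_{l}$, and the cells of $Q$, its parent and its children. The translation carries all these objects to the corresponding ones for $Q'$. Only the labels change, and by at most $8|\lambda_{Q}-\lambda_{Q'}|$. They enter $\nabla H^{j}$ affinely, with bounded coefficients. Therefore, with $\tilde x=x+x_{Q'}-x_{Q}$,
\[
|\nabla W_{J}(x)-\nabla W_{J}(\tilde x)|\lesssim|\lambda_{Q}-\lambda_{Q'}|.
\]
Moreover $|\tilde x-x'|=s_{k}|\xi-\xi'|\leq\rho_{k}$, so the segment from $\tilde x$ to $x'$ lies in $N(Q')$. Now \eqref{determ} follows from \eqref{Wbounds}.

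Taking $J=I$ gives the first estimate in (b). The only phases that contribute to $\nabla w(x)$ or $\nabla w(x')$ contain one of the levels $k-1$, $k$, $k+1$. There are boundedly many of them, and they satisfy $t_{J}\leq2a_{k}$. So \eqref{determ} and \eqref{clock} give the second estimate.
\end{proof}

\subsection{Rigidity within one phase}
Fix a square $Q_{*}$ whose level is the first level of block $i_{0}+1$, and put
\[
\cK=\nabla u(Q_{*}\setminus S),\qquad d_{\cK}=\operatorname{dist}(\cdot,\cK).
\]
Since $T_{k}\to\infty$, the map $\nabla u$ is proper on $Q_{*}\setminus S$, and so $\cK$ is closed. For the same reason there is a smooth Lipschitz function $\sigma\colon\R^{N_{0}\times2}\to(0,1]$ such that $\sigma(z)\leq t_{i}$ whenever $|z-\nabla u(x)|\leq1$ for some $x$ with $k(x)$ in block $i$. Define the Lipschitz function
\[
\Pi=\sqrt{\sigma^{2}+d_{\cK}^{2}}-\sigma\ \geq\ \tfrac13\min\{d_{\cK},\,d_{\cK}^{2}/\sigma\}.
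\]
This subsection and the next are devoted to the following estimate.

\begin{proposition}\label{prop:rigid}
If $q$ is a sufficiently large absolute constant, then there is $C_{*}$ such that
\[
\EE E_{A}(\nabla\varphi)\leq C_{*}\,\EE\Pi(A+\nabla\varphi)
\]
for all $A\in\R^{N_{0}\times2}$ and all Lipschitz maps $\varphi\colon\T\to\R^{N_{0}}$.
\end{proposition}

Fix $A$ and $\varphi$, and put $\Psi=A+\nabla\varphi$ and $\varepsilon=\EE\Pi(\Psi)$. Choose a measurable map $X\colon\T\to Q_{*}\setminus S$ such that $Z=\nabla u(X)$ is a point of $\cK$ nearest to $\Psi$. Write $a=a_{k(X)}$ and $T=T_{k(X)}$. Decompose
\[
\Psi=Z+R_{1}+R_{2},\qquad R_{2}=(\Psi-Z)\one_{\{d_{\cK}(\Psi)\leq\sigma(\Psi)\}}.
\]
By the choice of $\sigma$ and $\Pi$,
\begin{equation}\label{errors}
\EE|R_{1}|\leq3\varepsilon,\qquad|R_{2}|\leq t_{i}\leq a,\qquad|R_{2}|^{2}\leq3t_{i}\,\Pi(\Psi),
\end{equation}
where $i$ is the block containing $k(X)$. In particular $\EE|R_{2}|^{2}\leq3\varepsilon$. From now on a prime denotes an independent copy, so that $2\Var Z=\EE|Z-Z'|^{2}$.

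\begin{lemma}\label{lem:phase}
Let $I=\{k_{1},\dots,k_{2}\}$ be a phase, and write $t,\delta,\Lambda$ for $t_{I},\delta_{I},\Lambda_{I}$. Let $\cG$ be the event $\{k_{1}+3\leq k(X)\leq k_{2}-3\}$. For a colour $j$, let $\cD_{j}\subset\cG$ be the event that in addition $X\in B_{c,2}$ for a cell $c$ of $I$ of colour $j$, and put $\kappa=\kappa_{c}(X)$ on $\cD_{j}$. Then there is a colour $j$ such that, with $\cD=\cD_{j}$, the quantity
\[
\cN=\PP(\cD^{c})+\EE\bigl[|\kappa-\kappa'|^{2}\one_{\cD}\one_{\cD'}\bigr]
\]
satisfies
\begin{equation}\label{phaseest}
t^{2}\cN\lesssim\delta^{-4}\Lambda^{2}t\,\varepsilon+\delta^{-2}t\,\EE\bigl[(a+t)\one_{\cG^{c}}\bigr].
\end{equation}
\end{lemma}

\begin{proof}
Let $r$ be the class of $I$. Consider the rows of $\Psi/t$ that correspond to $w_{r}$, and write them as $\tilde Z+\tilde R_{1}+\tilde R_{2}$. Here $\tilde Z=\nabla W_{I}(X)\one_{\cG}$, and $\tilde R_{2}$ consists of the corresponding rows of $R_{2}\one_{\cG}/t$. On $\cG$ we have $\nabla w_{r}(X)=t\nabla W_{I}(X)$, and the number $t_{i}$ in \eqref{errors} is at most $16t$. Therefore
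\[
|\tilde Z|+|\tilde R_{2}|\lesssim1,\qquad\EE|\tilde R_{2}|^{2}\lesssim\varepsilon/t,\qquad\EE|\tilde R_{1}|\lesssim\bigl(\varepsilon+\EE[a\one_{\cG^{c}}]\bigr)/t .
\]
Let $\omega$ be the maximum of $|\EE M(\tilde Z)-M(\EE\tilde Z)|$ over all $2\times2$ minors $M$. By Lemma \ref{lem:minors},
\begin{equation}\label{omega}
\omega\lesssim\bigl(\varepsilon+\EE[a\one_{\cG^{c}}]\bigr)/t+\bigl(\varepsilon\Var\tilde Z/t\bigr)^{1/2}.
\end{equation}

\emph{Step 1. Concentration on one colour.} On $\cG$ we have $\nabla(y_{k_{1}}-y_{k_{2}})(X)=\Id$. Since $\eta$ is radially nonincreasing, $\nabla Y^{j}(X)$ is symmetric and positive semidefinite on $\cG$. It equals $\Id$ on $\cG\setminus\cD_{j}$. Hence
\[
\mathbf{Y}^{j}:=\EE[\nabla Y^{j}(X)\one_{\cG}]\geq p_{j}\Id,\qquad\text{where }p_{j}=\PP(\cG\setminus\cD_{j}).
\]
Moreover $\nabla Y^{j}$ vanishes on the discs $B_{c,1}$ of the cells of $I$ of colour $j$, and these discs contain the support of $V^{j}$. So every minor formed from a row of $\nabla V^{j}$ and a row of $\nabla Y^{j}$ vanishes identically. It follows that each row $b$ of $\EE[\nabla V^{j}(X)\one_{\cG}]$ satisfies
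\[
p_{j}|b|\leq|\mathbf{Y}^{j}b^{\perp}|\lesssim\omega .
\]
On the other hand, $\sum_{j}\operatorname{div}V^{j}(X)=2\delta^{2}$ on $\cG$, by \eqref{flux}. Choosing $j$ so that $p_{j}$ is minimal, we obtain $\delta^{2}\PP(\cG)p_{j}\lesssim\omega$. Hence
\[
\PP(\cD^{c})=p_{j}+\PP(\cG^{c})\lesssim\delta^{-2}\omega+\PP(\cG^{c}).
\]

\emph{Step 2. Concentration of the code.} Let $z$ be the $2\times2$ block of $\tilde Z$ that belongs to one of the three complex components of $H^{j}$. On $\cD$ we have $z^{-}=0$, and $z^{+}$ is the corresponding component of $\kappa$. Since $\Var z^{+}-\Var z^{-}=\EE\det z-\det\EE z$, we get $\Var z^{+}\lesssim\omega+\PP(\cD^{c})$. Together with Step 1 this gives
\begin{equation}\label{Nomega}
\cN\lesssim\delta^{-2}\omega+\PP(\cG^{c}).
\end{equation}

\emph{Step 3. Conclusion.} Lemma \ref{lem:map}(b) gives $\Var\tilde Z\lesssim\Lambda^{2}\cN$. Insert this into \eqref{omega}, and the result into \eqref{Nomega}. The term $\delta^{-2}\Lambda(\varepsilon\cN/t)^{1/2}$ is absorbed by Young's inequality. Multiplying by $t^{2}$ yields \eqref{phaseest}.
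\end{proof}

\subsection{Global rigidity}\label{sec:rigid}
We now prove Proposition \ref{prop:rigid}. Write $g$ for $g(X)$, and put
\[
\tau=\partial v(X),\qquad\cV=\EE\min\{|\tau-\tau'|^{2},1\}.
\]
Lemma \ref{lem:CZ}, applied to the rows of $v$, gives
\begin{equation}\label{loop}
\cV\lesssim\varepsilon+\Var\bar\partial v(X).
\end{equation}

\emph{Step 1. Localization in the level.} Let $k_{0}$ be a median of $k(X)$, so that $\PP(k(X)\leq k_{0})$ and $\PP(k(X)\geq k_{0})$ are both at least $\frac12$. Put
\[
t_{0}=a_{k_{0}},\qquad D=\min\{|T-T_{k_{0}}|,1\},\qquad\cC=\bigl\{|T-T_{k_{0}}|<\tfrac12qt_{0}\bigr\}.
\]
By \eqref{cone} we have $\frac12t_{0}\leq a\leq\frac32t_{0}$ on $\cC$. By \eqref{cone} and $a_{k}\leq1/q$ we have $a+t_{0}\lesssim D/q$ on $\cC^{c}$.

Fix an outcome in $\cC^{c}$. With probability at least $\frac12$, the level $k_{0}$ lies weakly between $k(X)$ and $k(X')$. In that case $|T-T'|\geq|T-T_{k_{0}}|\geq\frac12qt_{0}$, and \eqref{cone} gives $a+a'\leq5|T-T'|/q$. For large $q$, Lemma \ref{lem:map}(a) then yields $|\tau-\tau'|\geq\frac12|T-T'|$. Hence
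\begin{equation}\label{tail}
\EE[D^{2}\one_{\cC^{c}}]\leq8\cV,\qquad\EE\bigl[(a+t_{0})^{2}\one_{\cC^{c}}\bigr]\lesssim\cV/q^{2}.
\end{equation}

We shall apply Lemma \ref{lem:phase} to a phase $I$ for which $t=t_{I}$ satisfies $t\leq t_{0}\leq16t$. To estimate $\EE|g-g'|^{2}$ we distinguish three kinds of pairs of outcomes.
\begin{itemize}
\item If both lie in $\cC\cap\cD$, we use Lemma \ref{lem:map}(b).
\item If both lie in $\cC$ but not both in $\cD$, we use $|g-g'|\lesssim t$.
\item If one lies outside $\cC$, we use $|g|\lesssim a$ and \eqref{tail}.
\end{itemize}
The result is
\begin{equation}\label{varg}
\Var g\lesssim t^{2}\Lambda^{2}\cN+\cV/q^{2}.
\end{equation}

\emph{Step 2. The case where a slow level lies within distance $3q$ of $k_{0}$.} Let $I$ be the block containing this slow level, say block $i$. Then $k_{0}\in I$ and $t\leq t_{0}\leq8t$.

The levels $k_{1}+3,\dots,k_{1}+q+2$ and $k_{2}-q-2,\dots,k_{2}-3$ are fast and have amplitude at least $1/(4q)$. On $\cG^{c}$ one of these two groups separates $k(X)$ from $k_{0}$, and so $|T-T_{k_{0}}|\geq\frac14>\frac12qt_{0}$. Thus $\PP(\cG^{c})\lesssim\cV$ by \eqref{tail}. Since $t=q^{-1}M_{i}^{-9}$ and $M_{i}\geq q$, estimate \eqref{phaseest} gives
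\[
t^{2}\Lambda^{2}\cN\lesssim M_{i}^{8}\,t\,(\varepsilon+\cV)\leq(\varepsilon+\cV)/q^{2}.
\]
By \eqref{varg},
\begin{equation}\label{slowcase}
\Var\bar\partial v(X)\leq\Var g\lesssim\varepsilon+\cV/q^{2}.
\end{equation}

\emph{Step 3. The case where all levels within distance $3q$ of $k_{0}$ are fast.} Choose $\nu$ with $|k_{0}-q\nu|\leq q/2$, and let $I$ be the corresponding short phase. Then $t\leq t_{0}\leq16t$. Every level $l$ with $|T_{l}-T_{k_{0}}|<\frac12qt_{0}$ has $a_{l}\geq\frac12t_{0}$. Therefore $|k(X)-k_{0}|<q$ on $\cC$, and so $\cC\subset\cG$. Now \eqref{phaseest} and \eqref{tail} give
\begin{equation}\label{fastN}
t^{2}\cN\lesssim q^{2}\varepsilon+\cV/q^{2}.
\end{equation}

The factor $\Lambda^{2}\approx q^{2}$ in \eqref{varg} is too large to be absorbed in \eqref{loop}, so we estimate $\bar\partial v$ separately. Consider a pair of outcomes in $\cC\cap\cD$. Let $k,k'$ be the levels of the two cells, and $\xi,\xi'$ the first components of the codes. By \eqref{clock},
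\[
\nabla v(X)-\nabla v(X')=(T_{k}-T_{k'})\Id+\Delta,\qquad\Delta=a_{k}\Xi(\xi)-a_{k'}\Xi(\xi').
\]
By \eqref{cone},
\[
|\Delta|\lesssim t|\xi-\xi'|+|T_{k}-T_{k'}|/q\lesssim t|\xi-\xi'|+\bigl(|\tau-\tau'|+|\Delta|\bigr)/q .
\]
For large $q$ the last term can be absorbed. Also $|\tau-\tau'|\lesssim qt_{0}\leq1$ for such a pair. Thus
\[
|\bar\partial v(X)-\bar\partial v(X')|^{2}\lesssim t^{2}|\kappa-\kappa'|^{2}+q^{-2}\min\{|\tau-\tau'|^{2},1\}.
\]
Treating the other pairs as in Step 1 and using \eqref{fastN}, we obtain
\begin{equation}\label{fastcase}
\Var\bar\partial v(X)\lesssim t^{2}\cN+\cV/q^{2}\lesssim q^{2}\varepsilon+\cV/q^{2}.
\end{equation}

\emph{Step 4. Choice of $q$.} In both cases, \eqref{loop} together with \eqref{slowcase} or \eqref{fastcase} gives $\cV\lesssim q^{2}\varepsilon+\cV/q^{2}$. We now fix $q$ so large that the last term can be absorbed and the earlier requirements are met. From here on, constants may depend on $q$. Then $\cV\lesssim\varepsilon$, and \eqref{slowcase}, or \eqref{varg} with \eqref{fastN}, gives $\Var g\lesssim\varepsilon$.

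Since $\operatorname{Im}\tau$ is bounded, $\Var\operatorname{Im}\tau\lesssim\cV\lesssim\varepsilon$. The first component of $u$ is holomorphic, with bounded derivative $x$. Lemma \ref{lem:CZ} applied to its rows gives $\Var X\lesssim\varepsilon$.

Let $e$ be the unit matrix that equals $\Id/\sqrt2$ in the rows of $v$ and is zero elsewhere. Write $Z=\vartheta e+Z_{\perp}$ with $\vartheta=\sqrt2\operatorname{Re}\tau$, and put $s=\vartheta-\EE\vartheta$. We have shown that
\begin{equation}\label{summary}
\vartheta\geq-C,\qquad|Z_{\perp}|\leq C,\qquad\Var Z_{\perp}\lesssim\varepsilon,
\end{equation}
for a constant $C$. By Lemma \ref{lem:CZ} again,
\begin{equation}\label{sdecomp}
s=\Gamma+\Theta,\qquad\EE\Gamma=0,\qquad\EE\Gamma^{2}+\EE\min\{|\Theta|,1\}\lesssim\varepsilon,
\end{equation}
with real $\Gamma$ and $\Theta$. In particular $\EE\min\{s^{2},1\}\lesssim\varepsilon$.

\emph{Step 5. The unbounded direction.} The first two bounds in \eqref{summary} hold at every point of $\cK$. They imply that $E(z)-e\cdot z\lesssim1+d_{\cK}(z)$ for all $z$, while $E(A)\geq e\cdot A-1$. Hence
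\[
\EE E_{A}(\nabla\varphi)=\EE E(\Psi)-E(A)\lesssim1+\varepsilon,
\]
and we may assume that $\varepsilon\leq1$.

The field $\nabla\varphi-se$ is the sum of $R_{1}-\EE R_{1}$ and $Z_{\perp}+R_{2}-\EE(Z_{\perp}+R_{2})$. By \eqref{Eup}, \eqref{errors} and \eqref{summary}, it suffices to show that $\EE E_{A}(se)\lesssim\varepsilon$.

Write $A=r_{0}e+A_{\perp}$ with $A_{\perp}$ orthogonal to $e$. Then $|A_{\perp}|\lesssim1$ and $|r_{0}-\EE\vartheta|\lesssim1$. After enlarging $C$ we have $r_{0}\geq-C$ and $r_{0}+s\geq-C$. With $f(r)=(1+|A_{\perp}|^{2}+r^{2})^{1/2}$,
\[
E_{A}(se)=\int_{r_{0}}^{r_{0}+s}\bigl(f'(r)-f'(r_{0})\bigr)\dd r,\qquad0\leq1-f'(r)\lesssim(1+|r|)^{-2}\quad\text{for }r\geq-C .
\]
Thus $E_{A}(se)\lesssim1$ for $s\leq0$, and $E_{A}(se)\lesssim s/(1+|r_{0}|)^{2}$ for $s\geq0$. Also $E_{A}(se)\leq s^{2}$. Together these give
\begin{equation}\label{ray}
E_{A}(se)\lesssim\min\{s^{2},1\}+\frac{(s-1)_{+}}{1+|r_{0}|}.
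\end{equation}

Let $\psi(s)=\max\{-1,\min\{s,1\}\}$. Since $|\psi(s)-\Gamma|\leq\min\{|\Theta|,2\}+\Gamma^{2}$, we get $|\EE\psi(s)|\lesssim\varepsilon$ from \eqref{sdecomp}. Now $\EE s=0$ and $s=\psi(s)+(s-1)_{+}-(-s-1)_{+}$, so
\[
\EE(s-1)_{+}=\EE(-s-1)_{+}-\EE\psi(s)\lesssim(1+|r_{0}|)\,\PP(s<-1)+\varepsilon\lesssim(1+|r_{0}|)\,\varepsilon .
\]
By \eqref{ray}, $\EE E_{A}(se)\lesssim\varepsilon$. This proves Proposition \ref{prop:rigid}. \qed

\subsection{The integrand and conclusion}
Let $\Omega$ be an open square with $S\cap Q_{*}\subset\Omega\Subset\operatorname{int}Q_{*}$, and put $\cK_{0}=\nabla u(\overline\Omega\setminus S)$. This set is closed. The first two rows of $\nabla u(x)$ are a linear function of $x$ and determine $x$. So near each point of $\cK_{0}$ the set $\cK$ is the graph of a smooth map. Consequently $d_{\cK}^{2}$, and hence $\Pi$, is smooth near $\cK_{0}$.

\begin{proposition}\label{prop:F}
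There is an integrand $F\in\CC^{\infty}(\R^{N_{0}\times2})$ of linear growth such that $F\geq0$, $F=0$ on $\cK_{0}$, and $F-E$ is quasiconvex.
\end{proposition}

\begin{proof}
Put $G=3C_{*}\Pi-2E$, a Lipschitz function. By Proposition \ref{prop:rigid},
\begin{equation}\label{Gbound}
\EE G(A+\nabla\varphi)\geq-2E(A)+\EE E_{A}(\nabla\varphi)
\end{equation}
for all $A$ and $\varphi$. Hence $-2E\leq G^{\qc}\leq G$, and $G^{\qc}$ is Lipschitz and quasiconvex. The function $F_{0}=G^{\qc}+2E$ satisfies $0\leq F_{0}\leq3C_{*}\Pi$. It remains to make it smooth.

\emph{Step 1. $F_{0}$ is smooth near $\cK_{0}$.} We argue as in \cite[Lemma 2.2]{AF89} and \cite[Section 5]{GK}. Let $A_{0}\in\cK_{0}$. Then $G(A_{0})=-2E(A_{0})$, so \eqref{Gbound} and \eqref{Elow} give
\[
\EE G_{A_{0}}(\nabla\varphi)\geq c\,\EE E(\nabla\varphi)
\]
with $c=c(A_{0})>0$. Choose $\rho>0$ such that $G$ is smooth near the closed ball of radius $2\rho$ about $A_{0}$. If $A$ is close enough to $A_{0}$, then $|G_{A}(z)-G_{A_{0}}(z)|\leq cE(z)$ for all $z$. For $|z|\leq\rho$ this follows from Taylor's formula and the uniform continuity of $G''$. For $|z|>\rho$ it follows from
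\[
|G_{A}(z)-G_{A_{0}}(z)|\leq2\operatorname{lip}(G)|A-A_{0}|+|G'(A)-G'(A_{0})|\,|z| .
\]
So $G$ is quasiconvex at every such $A$. Therefore $\cK_{0}$ has an open neighbourhood $\mathcal{U}$ on which $F_{0}=3C_{*}\Pi$ and this function is smooth.

\emph{Step 2. Smoothing away from $\cK_{0}$.} We use a regularized maximum, compare \cite[Chapter I, \S5]{Dem}. Choose smooth functions $\psi_{i}$ with values in $[0,1]$, $i\geq1$, whose supports are compact, locally finite and disjoint from $\cK_{0}$, and such that the interiors of the sets $\{\psi_{i}=1\}$ cover the complement of $\mathcal{U}$.

Since $E''>0$, there is $\epsilon_{i}\in(0,1)$ such that $E+4\epsilon_{i}\psi_{i}$ is convex. Let $G_{i}$ be a mollification of $G^{\qc}$ with $|G_{i}-G^{\qc}|\leq\epsilon_{i}/2$, and put
\[
F_{i}=G_{i}+2E+\epsilon_{i}(4\psi_{i}-2).
\]
Then $F_{i}$ is smooth, $F_{i}-E$ is quasiconvex, and $F_{i}\leq F_{0}+3$. Moreover
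\[
F_{i}>F_{0}+\epsilon_{i}\quad\text{where }\psi_{i}=1,\qquad F_{i}<F_{0}-\epsilon_{i}\quad\text{where }\psi_{i}=0 .
\]
Let $\zeta_{1},\zeta_{2},\dots$ be independent random variables with a common smooth density supported in $[-1,1]$. Define $F(z)$ as the expected value of
\[
\max\Bigl\{F_{0}(z),\ \sup_{i\geq1}\bigl(F_{i}(z)+\epsilon_{i}\zeta_{i}\bigr)\Bigr\}.
\]
Locally only finitely many indices $i$ matter, and on $\cK_{0}$ none does. Thus $F_{0}\leq F\leq F_{0}+4$, and $F=0$ on $\cK_{0}$. Maxima and averages preserve quasiconvexity, so $F-E$ is quasiconvex.

Near a point of $\mathcal{U}$, the function $F-F_{0}$ is a mollification of $\max\{0,r_{1},\dots,r_{p}\}$ evaluated at finitely many of the smooth functions $F_{i}-F_{0}$. Near a point outside $\mathcal{U}$, the term $F_{0}$ can be dropped from the maximum. There $F$ is a mollification of $\max\{r_{1},\dots,r_{p}\}$ evaluated at finitely many of the $F_{i}$. In both cases $F$ is smooth.
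\end{proof}

We can now complete the proof of Theorem \ref{thm:example}. Let $n\geq2$ and $N\geq N_{0}$. For $z\in\M$ let $\hat z$ be its upper left $N_{0}\times2$ block. Define
\[
\tilde F(z)=F(\hat z)+E(z)-E(\hat z),\qquad\tilde u(x)=\bigl(u(x_{1},x_{2}),0\bigr)
\]
on a cube $\tilde\Omega=\Omega\times\Omega''$, where $\Omega''\subset\R^{n-2}$. The integrand $\tilde F$ is smooth, nonnegative and of linear growth. By Fubini's theorem, $(\tilde F-E)(z)=(F-E)(\hat z)$ is quasiconvex. So (H0), (H1) and (H2) hold with $\ell=1$.

Since $S$ is Lebesgue null, $\tilde F(\nabla\tilde u)=0$ almost everywhere. As $\tilde u\in\WW^{1,p}$ for all $p<\infty$ and $\tilde F,\tilde F^{\infty}\geq0$, the map $\tilde u$ is a minimizer.

It is smooth off $(S\cap Q_{*})\times\Omega''$, and by Lemma \ref{lem:map}(a) its gradient is unbounded near every point of this set. Hence $\Sigma_{\tilde u}=(S\cap Q_{*})\times\Omega''$. Put $\gamma_{0}=148q$. By Lemma \ref{lem:cantor}, the measure $\varpi\otimes\mathscr{L}^{n-2}$ gives mass at most $c(n)r^{n}\log^{\gamma_{0}}(1/r)$ to every ball of small radius $r$. It gives positive mass to $\Sigma_{\tilde u}$. Therefore $\HH^{n,\gamma_{0}}(\Sigma_{\tilde u})>0$. \qed

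\section{Extensions}\label{sec:ext}
In Section \ref{sec:main}, minimality was used for \eqref{lebpt} only through Proposition \ref{prop:cacc}, and the argument tolerates an error of logarithmic size. Following \cite[Section 5]{GK}, we call $u$ an \emph{$\omega$-almost minimizer} if
\[
\int_{B_{r}}F(Du)\leq\int_{B_{r}}F(Dv)+\omega(r)\bigl(|Dv|(B_{r})+\Leb(B_{r})\bigr)
\]
whenever $B_{r}\Subset\Omega$ and $u-v$ has compact support in $B_{r}$.

\begin{theorem}
Let $F$ be continuous and satisfy $\mathrm{(H1)}$ and $\mathrm{(H2)}$. Let $u$ be an $\omega$-almost minimizer, where $\omega(r)=O(\log^{-1/2}(1/r))$ as $r\searrow0$. Then for every $0<\gamma<\frac14$, property \eqref{lebpt} holds at $\HH^{n,\gamma}$ almost every point of $\Omega$.
\end{theorem}

\begin{proof}
The competitor $v$ in the proof of Proposition \ref{prop:cacc} satisfies $|Dv|(B_{r})\leq|A|\Leb(B_{r})+|Du|(B_{r})+I_{s}$. For small $r$ that proposition therefore holds with a larger constant and with the additional term
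\[
C\omega(r)\bigl(\langle A\rangle\Leb(B_{r})+|Du|(B_{r})\bigr)
\]
on the right. In Proposition \ref{prop:scale} this term adds at most $Cm\,\omega(r)\leq CmK^{-1/2}$ to $\int_{U_{m}}\mathscr{E}\dd y$. So that proposition remains valid, and the covering argument is unchanged.
\end{proof}

\end{document}
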